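\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\OptSER}{\mathrm{Opt}_{\mathrm{SER}}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}

\title{A $9/8$ Integrality Gap Upper Bound for TSP\\ with Distances One and Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We round the subtour elimination relaxation of the symmetric traveling salesperson problem with distances one and two. The rounding contracts tight vertex sets until a half-integral solution with a simple structure remains. We obtain the following results.
\begin{itemize}
\item The integrality gap is at most $9/8$, with no restriction on the instance and no additional inequalities. The previous upper bound was $5/4$, and the conjectured value is $10/9$.
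\item For each $\varepsilon>0$, a tour of cost at most $9/8+\varepsilon$ times the LP value can be found in polynomial time. This improves on the approximation ratio $8/7$ of Berman and Karpinski.
\item The bound $10/9$ holds, and is tight, if the cost-one edges in the support of some optimal LP solution contain no cycle of length five.
\end{itemize}
\end{abstract}

\section{Introduction}

In the symmetric traveling salesperson problem with distances one and two, $(1,2)$-STSP, we are given a complete graph $G$ on $n$ vertices whose edges cost one or two, and we look for a cheapest Hamiltonian cycle. The problem amounts to covering the graph of cost-one edges by few vertex-disjoint paths.

The standard lower bound on the optimal cost $\Opt(G)$ is the value $\OptSER(G)$ of the \emph{subtour elimination relaxation} (SER). The supremum of $\Opt(G)/\OptSER(G)$ is the \emph{integrality gap}. For $(1,2)$-STSP it is at least $10/9$~\cite{Wil}, and Qian, Schalekamp, Williamson and van Zuylen~\cite{QSWZ} conjectured that this is its exact value. They proved the upper bound $5/4$. Mnich and M\"omke~\cite{MM} obtained $5/4$ for SER with one cutting plane added.

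\subsection{Our Contributions}

First, we show that every instance satisfies
\[
\Opt(G)\le\OptSER(G)+n/8 .
\]
Since $\OptSER(G)\ge n$, the integrality gap is at most $9/8$ (Theorem~\ref{thm:main}). This also improves the special-case bounds $26/21$ for $\OptSER(G)=n$~\cite{QSWZ} and $7/6$ for half-integral solutions~\cite{MM}.

Second, the proof gives a polynomial-time $(9/8+\varepsilon)$-approximation algorithm (Theorem~\ref{thm:alg}). For $\varepsilon<1/56$ this is below $8/7$, the best ratio previously known even in comparison with an optimal tour.

Third, we compute a tour of cost at most $\OptSER(G)+(n+\nu)/9$. Here $\nu$ is the maximum number of vertex-disjoint $5$-cycles among the cost-one edges in the support of an optimal solution (Theorem~\ref{thm:nine}). The conjectured bound therefore holds when $\nu=0$, for instance when the cost-one edges form a bipartite graph. We do not prove the conjecture in general.

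\subsection{Overview of Techniques}

Without subtour constraints, the LP has a half-integral optimum whose fractional edges form odd cycles. Such a solution is easy to round, except that it may contain short integral cycles. We move from the SER solution towards it along a line segment. When a vertex set reaches a prescribed threshold, we contract the set and choose a new half-integral target.

There are two thresholds. A set of three or four vertices is contracted when its subtour constraint becomes tight. It can then be treated like a single vertex at no loss. For a set spanned by a cycle of length five to eight, we let the cut value fall from two to \emph{one}. We then contract the set to a vertex of degree one, which stands for the end of a path. A cycle can be entered anywhere, so no further condition on the set is needed.

The analysis places one coin on each vertex and collects four coins for each path end. It falls short only on certain tree-like components. We exclude these by applying the second threshold to them as well.

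\subsection{Related Work}

Papadimitriou and Yannakakis~\cite{PY} gave a $7/6$-approximation for $(1,2)$-STSP. Berman and Karpinski~\cite{BK} reached $8/7$, and Adamaszek, Mnich and Paluch~\cite{AMP} obtained that ratio with a faster algorithm. Approximating the problem within a factor below $2639/2634$ is $\mathsf{NP}$-hard~\cite{LSZ}.

The bound $10/9$ was known for $n\le12$ and for connected canonical fractional $2$-matchings~\cite{QSWZ}. Mnich and M\"omke~\cite{MM} proved it for optimal basic solutions of value $n$ with subcubic support.

We use several earlier ideas. The odd-cycle structure of fractional matchings is due to Balinski~\cite{Bal}. The last step in the proof of Lemma~\ref{lem:half} is the operation by which Qian et al.~\cite{QSWZ} make a solution canonical, and their $10/9$ bound also relies on having three vertices on each path of $1$-edges. Coin arguments for locally optimal $2$-matchings appear in~\cite{BK,MM}, and are related to Reed's work on path covers of cubic graphs~\cite{Reed}. Shrinking tight sets and replacing short cycles by matching gadgets are standard tools; see~\cite{AMP} for the latter.

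\section{Subtour Elimination Linear Programming Relaxation}

\subsection{Notation}

Let $V$ be the vertex set of $G$, with $n=|V|\ge3$. For $S\subseteq V$, let $\delta(S)$ and $E(S)$ be the sets of edges with exactly one end and with both ends in $S$, respectively. For a vector $x$ and an edge set $A$ we write $x(A)=\sum_{e\in A}x_e$. A \emph{path cover} of a graph is a set of vertex-disjoint paths that contains all vertices. A single vertex counts as a path.

\subsection{The Linear Program and Path Covers}

SER minimizes $\cost(x)=\sum_e\cost(e)x_e$ subject to
\[
x\ge0,\qquad x(\delta(v))=2\quad(v\in V),\qquad x(\delta(S))\ge2\quad(\emptyset\ne S\subsetneq V).
\]
Throughout, we fix an optimal solution $\hat x$. Let $H$ be the graph on $V$ formed by the cost-one edges in the support of $\hat x$, and let $y$ be the restriction of $\hat x$ to $H$. Define
\[
\df(S)=\sum_{v\in S}\bigl(2-y(\delta(v))\bigr),\qquad D=\df(V).
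\]
Then $\OptSER(G)=n+D/2$. For $\emptyset\ne S\subsetneq V$ we have
\begin{equation}\label{eq:sub}
y(\delta(S))+\df(S)=2|S|-2y(E(S))\ge2 .
\end{equation}
A path cover of $H$ with $p$ paths extends to a tour of cost at most $n+p$. Our aim is thus a path cover with $p\le D/2+n/8$.

If $n\le8$ and $H$ is Hamiltonian, enumeration finds a tour of cost $n$, and all our theorems hold. We exclude this case from now on.

\section{Contracting Tight Sets}

A set $Q\subseteq V$ is \emph{$k$-flexible} if, for every $v\in Q$, the graph $H[Q]$ has a path cover with at most $k$ paths in which $v$ is the end of a path. We call $Q$ \emph{short} if $5\le|Q|\le8$ and $H[Q]$ is Hamiltonian. Short sets are $1$-flexible, and $V$ is not short.

For an integer $L\ge0$, let $\T_L$ consist of
\begin{itemize}
\item all short sets $Q$, with $k(Q)=1$, and
\item all other sets $Q\subsetneq V$ with $|Q|\le L$ that are $k$-flexible for some $k\ge1$ with $|Q|\ge8k-1$. We let $k(Q)$ be the least such $k$.
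\end{itemize}
We fix $L$ for now and choose its value in the proofs of the theorems.

We maintain a partition $\B$ of $V$ into \emph{blocks}. Each block $B$ has a capacity $b(B)$ and is of one of three kinds.
\begin{itemize}
\item A \emph{singleton} is one vertex. It has capacity two.
\item A \emph{small block} has three or four vertices and capacity two. It comes with at least two disjoint nonempty subsets, called \emph{ports}. Any two vertices in different ports are the ends of a Hamiltonian path of $H[B]$.

A small block with three vertices is a \emph{$3$-block}. We require it to be either a \emph{triangle block}, which is a triangle of $H$ with three one-vertex ports, or a \emph{path block}, which is a path of $H$ whose two ends are the ports.
\item A \emph{tail} is a member of $\T_L$. It has capacity one.
\end{itemize}

Let $E_\B$ be the set of edges of $H$ between different blocks, omitting those that meet a small block outside its ports. Let $P(\B)$ be the polytope of all $x\in[0,1]^{E_\B}$ with
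\[
x(\delta(B))\le b(B)\ \text{ for all blocks }B,\qquad x(\delta(\pi))\le1\ \text{ for all ports }\pi .
\]
We regard $x$ as zero outside $E_\B$. The \emph{slack} of a union $S$ of blocks is
\[
s_x(S)=\sum_{B\in\B,\,B\subseteq S}b(B)-2x(E(S)).
\]
The capacity constraints give $x(\delta(S))\le s_x(S)$.

A union $S\ne V$ of at least two blocks is \emph{critical} if $|S|\in\{3,4\}$ or $S\in\T_L$. Its \emph{threshold} is $\theta(S)=2$ in the first case and $\theta(S)=1$ in the second. A vector $x\in P(\B)$ is \emph{admissible} if $s_x(S)\ge\theta(S)$ for all critical sets $S$. It is \emph{strictly admissible} if all these inequalities are strict. By \eqref{eq:sub}, the vector $y$ is admissible for the partition into singletons, and $s_y(V)=D$.

\begin{lemma}\label{lem:ports}
Let $|S|\in\{3,4\}$, and let $z$ assign values in $[0,1]$ with sum $|S|-1$ to the edges of $H[S]$. Suppose that $r(v):=2-z(\delta(v))\in[0,1]$ for all $v\in S$. Then $S$ can be made a small block such that $r$ is zero outside the ports and $r(\pi)\le1$ for each port $\pi$.
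\end{lemma}

\begin{proof}
The support $Z$ of $z$ has no isolated vertex and at least $|S|-1$ edges. If it has exactly $|S|-1$ edges, they all have value one. Then $Z$ is a path, and its ends serve as ports. If $|S|=3$ and $Z$ is a triangle, we take three one-vertex ports. In the remaining cases $|S|=4$ and $Z$ has at least four edges.

Suppose that $Z$ contains a cycle $abcd$. Consecutive vertices of the cycle are the ends of a Hamiltonian path. If $bd\in Z$, we make $\{a\}$ and $\{c\}$ ports, which is justified by the path $abdc$. If $bd\notin Z$, we make $\{a,c\}$ one port. In that case every edge of $Z$ meets $\{a,c\}$, so $r(a)+r(c)\le4-3=1$. We treat $b$ and $d$ in the same way.

Otherwise $Z$ is a triangle $abc$ with a pendant edge $cd$. From $r(d)\le1$ we get $z_{cd}=1$, and hence $z_{ac}+z_{bc}\le1$. As the total is three, $z_{ab}=1$ and $z_{ac}+z_{bc}=1$. Thus $r(c)=0$ and $r(a)+r(b)=1$. We take the ports $\{d\}$ and $\{a,b\}$.
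\end{proof}

\begin{lemma}\label{lem:contract}
Let $x$ be admissible, and let $S$ be critical with $s_x(S)=\theta(S)$. Then the blocks in $S$ can be replaced by one block of capacity $\theta(S)$ such that $x$, restricted to the edges between the new blocks, is admissible and $s_x(V)$ is unchanged.
\end{lemma}

\begin{proof}
We have $x(\delta(S))\le s_x(S)=\theta(S)$, so the new capacity constraint holds. If $S\in\T_L$, it becomes a tail. Otherwise we construct $z$ as in Lemma~\ref{lem:ports}, such that $r(v)$ is at least the $x$-value of the edges from $v$ to $V\setminus S$. The lemma then provides ports that $x$ respects.

If $S$ consists of singletons, let $z$ be the restriction of $x$. Its sum is $|S|-1$. We have $x(E(S\setminus\{v\}))\le|S|-2$ for each $v\in S$, by the bound $x_e\le1$ if $|S|=3$ and by admissibility if $|S|=4$. Hence $r(v)\le1$.

Otherwise $S$ consists of a $3$-block $B$ and a singleton $v$, and the edges between them have total value one. On these edges let $z=x$. If $B$ is a path block, put $z=1$ on its two edges. If $B=\{u,u',u''\}$ is a triangle block, choose $\rho\colon B\to[0,1]$ with $\rho(B)=2$ and $\rho(w)\ge x(\delta(w))$ for all $w\in B$. Put $z_{uu'}=\rho(u'')$, and symmetrically for the other two edges. Then each $w\in B$ has $z$-degree $2-\rho(w)$ inside $B$. In both cases $z$ has the required properties.

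Finally, the new capacity equals the old slack of $S$. Therefore every union of new blocks keeps its slack. Every new critical set was critical before, so $x$ remains admissible.
\end{proof}

\section{Computing Structured Half-Integral Solutions}

Let $x\in P(\B)$ be half-integral. Edges of value $1$ are \emph{$1$-edges}, and edges of value $1/2$ are \emph{half-edges}. A \emph{strand} is a component of the graph whose vertices are the blocks and whose edges are the $1$-edges. Each strand is a path or a cycle of blocks.

At each block we pair the incident half-edges. We first pair any two that meet the same port. We then pair the others arbitrarily, leaving at most one unpaired. Each pair is called a \emph{node} of the block and of its strand. By the capacities, a strand has at most two nodes, and a strand containing a tail has at most one.

We call $x$, with such a pairing, \emph{structured} if the following hold.
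\begin{enumerate}
\item[(S1)] No half-edge is left unpaired at a block. The graph $F$, whose vertices are the nodes and whose edges are the half-edges, is a disjoint union of odd cycles.
\item[(S2)] A strand consisting of one singleton has no node. A strand consisting of two singletons has at most one node.
\end{enumerate}
The graph $F$ has no loops, so its cycles have length at least three.

\begin{lemma}\label{lem:half}
A structured vector that minimizes $s_x(V)$ over $P(\B)$ can be found in polynomial time.
\end{lemma}

\begin{proof}
Minimizing $s_x(V)$ is the same as maximizing $x(E_\B)$. Replace each edge by two opposite arcs of capacity one. Impose the block and port constraints separately on outgoing and on incoming arcs. Each of these two constraint families is laminar, so the result is a maximum flow problem. Averaging the two arcs of each edge in an integral optimum gives a half-integral optimum $x$ of $P(\B)$.

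We show that if $x$ is not structured, then another half-integral optimum has fewer half-edges. The pairing splits the half-edges into open and closed trails. To \emph{alternate} along a trail means to add $+1/2$ and $-1/2$ to its edges in turn. This preserves the sum of each pair of consecutive edges. It also respects the ports, since the half-edges at a port either form a pair or are a single edge.

If a trail is open, we alternate along it starting with $+1/2$. This is feasible because a block with an unpaired half-edge has unused capacity at least $1/2$. If a trail is closed and even, we alternate along it as well. Neither step lowers $x(E_\B)$. So we may assume (S1).

Alternating around an odd trail, starting at one of its nodes, changes the sum of that pair by $+1$ or $-1$, as we choose. We call this \emph{raising} or \emph{lowering} the node. It changes $x(E_\B)$ by $+1/2$ or $-1/2$.

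Let $v$ be a singleton with a node and no $1$-edge. If $v$ has only one node, raising it contradicts optimality. If $v$ has two nodes on different trails, we raise one and lower the other. If both lie on the same trail, then $v$ splits it into two closed trails, and we alternate along the even one.

Now let $u,v$ be singletons that are joined by a $1$-edge and have one node each. If the nodes lie on different trails, we raise both and set $x_{uv}=0$. Otherwise they split their trail into two parts, one of odd length. This part has at least three edges because $H$ is simple. We alternate along it starting with $+1/2$ and set $x_{uv}=1/2$.

Each step keeps $x$ feasible and optimal and reduces the number of half-edges.
\end{proof}

\begin{lemma}\label{lem:final}
There are a partition $\B$ and a structured, strictly admissible $x^*\in P(\B)$ with $s_{x^*}(V)\le D$. For fixed $L$ they can be found in polynomial time.
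\end{lemma}

\begin{proof}
Start with the partition into singletons and $x=y$. Repeat the following steps.
\begin{enumerate}
\item Compute $x^*$ by Lemma~\ref{lem:half}. If it is strictly admissible, stop.
\item Replace $x$ by the first point on the segment from $x$ to $x^*$ at which some critical set $S$ has slack $\theta(S)$.
\item Contract $S$ by Lemma~\ref{lem:contract}.
\end{enumerate}
Slacks are affine functions of $x$. Hence the point in step~2 exists and is admissible. Moreover $s_x(V)$ never increases, because $x^*$ minimizes it. Each round reduces the number of blocks, so there are fewer than $n$ rounds.

For fixed $L$ we can list all critical sets in polynomial time. To bound the size of the numbers, let $q$ be a common denominator of $x$, and put $s=s_x(S)$, $s^*=s_{x^*}(S)$ and $\theta=\theta(S)$. If step~2 moves $x$, the new point is $((\theta-s^*)x+(s-\theta)x^*)/(s-s^*)$. Since $s^*$ and $\theta$ are integers, this point has the common denominator $2q(s-s^*)\le4nq$. So all numbers have polynomial length.
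\end{proof}

\section{2-Matchings in the Support}

From now on, $\B$ and $x^*$ are as in Lemma~\ref{lem:final}, and strands, nodes and $F$ refer to $x^*$. For a matching $N$ of $F$, let $M(N)$ be the multigraph on the blocks formed by the $1$-edges and the edges of $N$. It respects all capacities. It also uses each port at most once, since two half-edges at one port belong to the same node. Thus its components are paths and cycles. A node not covered by $N$ is \emph{exposed}.

\begin{lemma}\label{lem:count}
If $M(N)$ has $c$ cycles and there are $e$ exposed nodes, then $H$ has a path cover with at most
\[
c+\frac12\Bigl(e+D+\sum_{\text{tails }Q}(2k(Q)-1)\Bigr)
\]
paths.
\end{lemma}

\begin{proof}
The sum of $2-\deg_{M(N)}(B)$ over all blocks is twice the number of path components of $M(N)$. It also equals $e+s_{x^*}(V)$ plus the number of tails.

Replace each small block by a Hamiltonian path that fits its incident edges. Replace each tail $Q$ by at most $k(Q)$ paths, one of which ends at its incident edge if there is one. This adds at most $k(Q)-1$ components. Finally, delete one edge from each cycle.
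\end{proof}

\begin{lemma}\label{lem:cycles}
Let $C$ be a cycle of $M(N)$ with $j$ edges of $N$. Then $C$ contains no tail. If $j\le1$, its blocks contain at least nine vertices. If $j\ge2$, it consists of $j$ strands with at least three vertices each.
\end{lemma}

\begin{proof}
Tails have degree at most one. The claim for $j\ge2$ follows from (S2), because each strand of $C$ has two nodes.

Let $j\le1$, and let $S$ be the union of the blocks of $C$. Then $H[S]$ is Hamiltonian and $s_{x^*}(S)\le j\le1$. If $|S|\le8$, then $S\ne V$ by our standing assumption. So $S$ is critical, which contradicts strict admissibility.
\end{proof}

A node is \emph{free} if it is exposed or its strand lies on a cycle of $M(N)$. An \emph{improvement} is an edge of $F$ between two free nodes that do not lie on the same cycle of $M(N)$. To apply it, we add it to $N$ and remove the other edges of $N$ at its ends.

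If one end lies on a cycle, this reduces the number of components of $M(N)$. Otherwise it increases $|N|$ and does not increase the number of components. So after $O(n^2)$ improvements we reach a matching that admits none. We call such a matching \emph{stable}.

A \emph{source} is an exposed node, or a cycle of $M(N)$ with exactly two edges of $N$.

\begin{lemma}\label{lem:private}
Let $N$ be stable. We can assign to each source two nodes that are not free and are joined to it by edges of $F\setminus N$, such that no node is assigned twice.
\end{lemma}

\begin{proof}
An exposed node has two neighbors in $F$. The four nodes of a cycle source cannot form a union of odd cycles of $F$. Since $F$ is $2$-regular, at least two of its edges leave these four nodes, and these edges are not in $N$.

By stability, the nodes reached in either case are not free. In particular they are covered by $N$. Each of them is therefore incident to only one edge of $F\setminus N$, and so it is reached only once.
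\end{proof}

We call the assigned nodes the \emph{private neighbors} of the source.

\section{Support Graphs with Few 5-Cycles}

\begin{theorem}\label{thm:nine}
Let $\nu$ be the maximum number of vertex-disjoint $5$-cycles in $H$. A tour of cost at most $\OptSER(G)+(n+\nu)/9$ can be found in polynomial time. For instances with $\nu=0$, the integrality gap is exactly $10/9$.
\end{theorem}

\begin{proof}
Take $L=0$, so that all tails are short, and let $N$ be stable. Give each vertex one coin, and give each five-vertex tail one extra coin. This uses at most $n+\nu$ coins.

Each tail pays $9/2$ coins and keeps at least $3/2$. By (S2), each strand now has at least $3/2$ coins for each of its nodes. A strand that is not on a cycle of $M(N)$ passes this amount to each of its nodes.

An exposed node collects $9/2$ coins from itself and its private neighbors. By Lemma~\ref{lem:cycles}, a cycle that is not a source has at least nine coins of its own. A cycle source has at least six and collects three more from its private neighbors.

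No coin is used twice. With $\ell$ tails we obtain $9c+\frac92(e+\ell)\le n+\nu$. Lemma~\ref{lem:count} now gives at most $D/2+(n+\nu)/9$ paths.

In the lower bound instance of~\cite{Wil} (see also~\cite{QSWZ}), the cost-one edges form two triangles joined by three disjoint paths of length two. It has LP value $9$ and optimum $10$. Its cycles of cost-one edges have lengths $3$, $6$, $7$ and $8$, so $\nu=0$.
\end{proof}

\section{Integrality Gap Upper Bound for Symmetric $(1,2)$-TSP}

We now dispense with the extra coins and collect four coins for each path end.

\subsection{Thin Nodes}

Let $\Gamma$ be the bipartite multigraph whose vertices are the strands and the cycles of $F$. It has one edge for each node, joining the strand and the cycle that contain this node. A cycle of $M(N)$ that uses edges of $N$ yields a closed trail in $\Gamma$ through its nodes. Hence it contains no node that is a bridge of $\Gamma$.

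A \emph{pentagon} is a five-vertex tail. A strand is \emph{simple} if it is a single pentagon with one node or a single $3$-block with two nodes. A node is \emph{thin} if it is a bridge of $\Gamma$ and the side containing its strand is a tree consisting of simple strands and triangles of $F$. A \emph{thin tree} is a component of $\Gamma$ that is a tree consisting of simple strands and triangles of $F$. The definitions give the following facts.
\begin{enumerate}
\item[(T1)] The node of a simple pentagon strand is thin.
\item[(T2)] A triangle of $F$ with three thin nodes belongs to a thin tree.
\item[(T3)] If a triangle of $F$ has two thin nodes and its third node belongs to a simple $3$-block strand, then the other node of that strand is thin.
\end{enumerate}

A thin tree with $t$ triangles has $t-1$ $3$-blocks and $t+2$ pentagons. Its blocks therefore contain $3(t-1)+5(t+2)=8t+7$ vertices. Their union has slack zero.

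\begin{lemma}\label{lem:eight}
If there are $\tau$ thin trees, then $H$ has a path cover with at most $D/2+(n+\tau)/8$ paths. Given $\B$ and $x^*$, it can be found in polynomial time.
\end{lemma}

\begin{proof}
Let $v_0,v_1,v_2$ be consecutive nodes of $F$ such that $v_0$ is exposed, $v_1$ is thin and $v_1v_2\in N$. A \emph{switch} replaces $v_1v_2$ by $v_0v_1$ in $N$. Since $v_1$ is a bridge of $\Gamma$, neither edge lies on a cycle of the respective $2$-matching. So a switch preserves $|N|$, the cycles of $M(N)$ and its number of components. After $O(n^2)$ improvements, each preceded by at most one switch, we reach a stable matching $N$ that remains stable after any single switch.

Give one coin to each vertex and one extra coin to each thin tree. Each tail $Q$ pays $4(2k(Q)-1)$ coins. A pentagon keeps one coin, and every other tail keeps at least two. By Lemma~\ref{lem:count}, it suffices to find eight further coins for each cycle of $M(N)$ and four for each exposed node.

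\smallskip\noindent\textbf{Thin trees.}
A thin tree with $t$ triangles contains no cycle of $M(N)$. By stability it has exactly $t$ exposed nodes. It holds $(t+2)+3(t-1)+1=4t$ coins, which suffices. From now on we consider only the other components of $\Gamma$.

\smallskip\noindent\textbf{Coins of nodes.}
A strand on a cycle of $M(N)$ gives its coins to that cycle. Every other strand distributes its coins to its nodes as follows.

By (S2), a strand that is not simple has at least two coins for each node. Here we use that a strand with two nodes and three vertices is a $3$-block. Indeed, three singletons joined by two $1$-edges would form a critical set of slack two. Such a strand gives two coins to each node.

A simple pentagon strand gives one coin to its node. A simple $3$-block strand with exactly one thin node gives one coin to that node and two to the other. Any other simple $3$-block strand gives $3/2$ coins to each node.

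Thus every node outside the cycles of $M(N)$ has at least one coin. By (T1), it has at least $3/2$ coins unless it is thin.

\smallskip\noindent\textbf{Cycles.}
By Lemma~\ref{lem:cycles}, a cycle that is not a source has at least nine coins. A cycle source has at least six and collects two more from its private neighbors.

\smallskip\noindent\textbf{Exposed nodes.}
An exposed node $v_0$ collects its own coins and those of its two private neighbors. If at most one of these three nodes is thin, the total is at least $1+3/2+3/2=4$. So assume that at least two are thin.

Suppose that the three nodes form a triangle of $F$. By (T2), the third node is not thin. By (T1) and (T3), it has two coins. The total is again at least four.

Otherwise $v_0$ lies on a cycle of $F$ of length at least five and has a thin neighbor $v_1$. Let $v_0,v_1,v_2,v_3$ be consecutive on this cycle. Then $v_1v_2\in N$, and $v_2$ is not free because $v_1$ is a bridge of $\Gamma$. We let $v_0$ collect the coins of $v_2$ as well, which brings the total to at least four.

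It remains to see that nobody else uses the coins of $v_2$. The node $v_3$ is not free, since otherwise $v_2v_3$ would be an improvement after the switch. As $v_2v_3$ is the only edge of $F\setminus N$ at $v_2$, the node $v_2$ is not a private neighbor of any source. Finally, $v_2$ determines its partner $v_1$, which determines $v_0$. So only one exposed node collects from $v_2$.
\end{proof}

\subsection{Thin Trees}

\begin{lemma}\label{lem:flexible}
The vertex set of a thin tree with $t$ triangles is $(t+1)$-flexible.
\end{lemma}

\begin{proof}
In each triangle, choose one node to \emph{expose} and take the opposite edge. No cycle arises, since this component of $\Gamma$ is a tree. The count in the proof of Lemma~\ref{lem:count} shows that any such choice yields $(t+(t+2))/2=t+1$ paths.

We need one variation. Suppose that an exposed node belongs to a path block. Both of its half-edges meet the same end $u$ of the block. To \emph{pass} at this node, we take these two half-edges instead of the opposite edge and drop the edge of the block at $u$. This moves $u$ from the end of a path to the interior of a path. The number of paths is unchanged, and the middle vertex of the block becomes an end.

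Now let $z$ be a vertex of the thin tree. If $z$ lies in a pentagon, we expose the node of that pentagon and open its cycle at $z$. If $z$ lies in a $3$-block, we expose both of its nodes, which lie on different triangles. We can then make $z$ an end, unless it is the middle vertex of a path block. In that case we pass at one of the two nodes.
\end{proof}

This lemma will exclude every thin tree except one that covers all of $V$. For that case we return to the original vector $y$.

\begin{lemma}\label{lem:whole}
If $V$ is the vertex set of a thin tree with $t$ triangles and $D<1/4$, then $H$ has a path cover with $t$ paths.
\end{lemma}

\begin{proof}
We first note the following fact.
\begin{quote}
$(*)$ If $S\ne\emptyset$, $u\notin S$ and $S\cup\{u\}\ne V$, then $H$ has an edge from $S$ to $V\setminus(S\cup\{u\})$.
\end{quote}
Otherwise $y(\delta(S))+y(\delta(S\cup\{u\}))=y(\delta(u))=2-\df(u)$. Adding \eqref{eq:sub} for $S$ and for $S\cup\{u\}$ then gives $\df(S)\ge1$, a contradiction.

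\smallskip\noindent\textbf{Case 1: $t\ge2$.}
Some triangle $T$ joins two pentagons $W,W'$ and a $3$-block $B$. Let $u,u'\in B$ be the ends of its edges to $W$ and $W'$, respectively. Expose the node of $W$, so that $W$ is a component and $W'$ is attached at $u'$.

Every vertex $z\notin W\cup W'\cup\{u'\}$ can be made an end by choices at the other triangles. For $z\notin B$, the choices in the proof of Lemma~\ref{lem:flexible} do not involve $T$. For $z\in B$, we expose the other node of $B$, and we pass there if $z$ is the middle vertex of a path block. Since $H[W]$ is Hamiltonian, an edge of $H$ from $W$ to any such $z$ joins two of the $t+1$ paths.

If $u\ne u'$, the edge of $T$ from $W$ to $u$ is such an edge. If $u=u'$, we apply $(*)$ to $S=W\cup W'$ and $u$. After possibly exchanging $W$ and $W'$, we again have such an edge.

\smallskip\noindent\textbf{Case 2: $t=1$.}
Here $V$ consists of three pentagons. By \eqref{eq:sub}, each of them is joined to one of the others by edges of total $y$-value more than $7/8$. Hence some pentagon $W$ is joined in this way to both others. Let $X,X'\subseteq W$ be the sets of vertices with a neighbor in the first and in the second of the other pentagons. A Hamiltonian path of $H[W]$ from $X$ to $X'$ extends to a Hamiltonian path of $H$. Assume that there is none.

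Then no vertex of $X$ is next to a vertex of $X'$ on the $5$-cycle of $W$. By $(*)$, the set $X\cup X'$ is not a single vertex. So we can label the cycle $abcde$ with $a\in X$ and $c\in X'$. It follows that $b\notin X\cup X'$, $d\notin X$ and $e\notin X'$. The chords $bd$ and $be$ are absent, because they would give the paths $aedbc$ and $abedc$. Thus $a$ and $c$ are the only neighbors of $b$ in $H$.

Suppose that $d\notin X'$ and $e\notin X$. Then all edges leaving $\{b\}$ or $\{d,e\}$ end in $\{a,c\}$. By \eqref{eq:sub} they have total value at least $4-D$. All edges leaving $W$ also meet $\{a,c\}$, so $y(\delta(W))\le D$, a contradiction.

By symmetry we may therefore assume $d\in X'$. This forces $X=\{a\}$. The argument for $b$, applied to the pair $a,d$, shows that $a$ and $d$ are the only neighbors of $e$. Since $y\le1$, we get $y_{ab}+y_{ae}\ge2-D$. So the edges from $W$ to the first of the other pentagons have total value at most $D$, again a contradiction.
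\end{proof}

\subsection{The Upper Bounds}

\begin{theorem}\label{thm:main}
Every instance $G$ of $(1,2)$-STSP on $n$ vertices satisfies $\Opt(G)\le\OptSER(G)+n/8$. In particular, the integrality gap of SER is at most $9/8$.
\end{theorem}

\begin{proof}
Take $L=n$. If there is no thin tree, Lemma~\ref{lem:eight} gives at most $D/2+n/8$ paths.

Otherwise, let $Q$ be the vertex set of a thin tree with $t$ triangles. Then $|Q|=8(t+1)-1$, and $Q$ is $(t+1)$-flexible by Lemma~\ref{lem:flexible}. If $Q\ne V$, it is a critical set of slack zero, which is impossible. Hence $Q=V$, and $H$ has a path cover with at most $t+1=(n+1)/8$ paths. For $D\ge1/4$ this is at most $D/2+n/8$. For $D<1/4$, Lemma~\ref{lem:whole} gives $t\le n/8$ paths.
\end{proof}

\begin{theorem}\label{thm:alg}
For each fixed $\varepsilon>0$, a tour of cost at most $(9/8+\varepsilon)\,\OptSER(G)$ can be found in polynomial time.
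\end{theorem}

\begin{proof}
Take $L=\lceil1/\varepsilon\rceil$. If $n\le L$, we find an optimal tour by enumeration and apply Theorem~\ref{thm:main}. Otherwise we solve SER and apply Lemmas~\ref{lem:final} and~\ref{lem:eight}. A thin tree with at most $L$ vertices would be a critical set of slack zero, so $\tau\le n/L\le\varepsilon n$. The resulting tour costs at most $\OptSER(G)+(1+\varepsilon)n/8$.
\end{proof}

The integrality gap thus lies between $10/9$ and $9/8$. Our analysis is tight on a triangle of $F$ that joins a pentagon and two $3$-blocks, which provides four coins where the conjecture requires $9/2$. By Theorem~\ref{thm:nine}, five-cycles are the only obstacle to reaching $10/9$ with this rounding.

\end{document}
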